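# On polynomials in three variables with acyclic fibers

Claude

*Autonomous unpublished manuscript*

Let $f\in\mathbb C[x,y,z]$ be a nonconstant polynomial, with fibers $F_b=f^{-1}(b)$ and general fiber $F$. We call $f$ a *coordinate* if it is a component of a polynomial automorphism of $\mathbb C^3$. A *plane* is a closed surface in $\mathbb C^3$ isomorphic to $\mathbb C^2$, and it is *rectifiable* if it is the zero set of a coordinate.

A space is *acyclic* if its reduced integral homology vanishes. Since $F$ has the homotopy type of a 2-dimensional complex, it is acyclic as soon as it is 2-connected. Write $\bar\kappa$ for the logarithmic Kodaira dimension.

**THEOREM**

Assume that $F$ is acyclic and that $f$ is not a coordinate. Then

(i) $\bar\kappa(F)=1$;

(ii) every smooth fiber of $f$ has $\bar\kappa\ge0$, so that no fiber is a plane;

(iii) $f$ has critical points, and none of them is isolated.

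The estimates of Dimca and Paunescu [DP] give at best $(n-1)$-connected fibers for a polynomial on $\mathbb C^{n+1}$. One more degree of connectivity makes the fibers contractible, and one expects this to constrain the polynomial severely. For $n=1$ the answer is the theorem of Abhyankar, Moh and Suzuki [AM], [Su]: a single fiber isomorphic to $\mathbb C$ makes the polynomial a coordinate. The Abhyankar–Sathaye conjecture is the corresponding statement for all $n$. It has recently been disproved in four or more variables [O1], [O2], and it is open in three.

In three variables, the strongest general result we know is due to Kaliman [Ka], using [KZ]: $f$ is a coordinate if all but finitely many of its fibers are planes. The conjecture is also known for semi-invariants of a $\mathbb C^*$-action [KKMR] and for equations of special shape, see [Sa], [Ki]. We do not settle the conjecture. We show that two planes suffice in Kaliman's theorem, and that the only obstruction to rectifying a single plane is homological.

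The exceptional case in the Theorem does occur.

**Example.** The polynomial
$$f=\frac{(xz+1)^2-(yz+1)^3}{z}$$
has contractible fibers with $\bar\kappa=1$ over all $b\neq0$, by tom Dieck and Petrie [tDP]. Its zero fiber is singular along the curve $xz+1=yz+1=0$.

Our main applications are the following.

**Corollary 1.** For a nonconstant $f\in\mathbb C[x,y,z]$ the following are equivalent:

(i) $f$ is a coordinate;

(ii) $f:\mathbb C^3\to\mathbb C$ is a locally trivial topological fibration;

(iii) $f$ has at most isolated critical points and its general fiber is acyclic;

(iv) two fibers of $f$ are planes.

**Corollary 2.** A plane $P\subset\mathbb C^3$ is rectifiable if any one of the following holds:

(i) $P$ is disjoint from another plane, or from any closed smooth acyclic algebraic surface;

(ii) the infinite cyclic cover of $\mathbb C^3\setminus P$ is acyclic;

(iii) some homeomorphism of $\mathbb C^3$ maps $P$ to a linear plane.

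In particular, any two disjoint planes can be made into parallel affine planes by a polynomial automorphism.

The main work is to exclude $\bar\kappa(F)=2$. We first show that $f$ would be isotrivial, by counting Euler characteristics in a minimal degeneration, much as Ohno [Oh] does in Kodaira dimension zero. Rigidity of such surfaces was conjectured by Flenner and Zaidenberg [FZ]; we prove what we need directly. We then attach a $\mathbb C^*$-threefold to each fiber and pass to a quotient surface, in the spirit of Koras and Russell's work on linearization. For $\bar\kappa(F)=1$ we use the Mason–Stothers inequality. Arguments of this type were applied to such surfaces by Kaliman and Makar-Limanov [KML].

*Proof of the Theorem*

A rational pluricanonical form of weight $N$ is called *logarithmic* if it has a pole of order at most $N$ along every divisor of every smooth birational model. A smooth variety has $\bar\kappa\geq0$ exactly when it carries a nonzero regular logarithmic pluricanonical form. There is none on $\mathbb C^n$.

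A *homology plane* is a smooth acyclic surface $S$. We use the following known facts.

**(H1)** ([F], [Mi]) $S$ is affine and factorial, has only constant units, and carries no nonzero regular logarithmic 2-form. The boundary of a simple normal crossing completion $\tilde X$ is a tree of rational curves which form a basis of $H^2(\tilde X,\mathbb Z)$. Moreover $\bar\kappa(S)\ne0$, and $\bar\kappa(S)=-\infty$ only for $S=\mathbb C^2$.

**(H2)** ([GM], [Mi]) If $\bar\kappa(S)=1$, the Iitaka fibration is a morphism $S\to\mathbb P^1$ with irreducible fibers. One fiber is $mL$, with $L\cong\mathbb C$ and $m\ge1$. All the others have support $\mathbb C^*$, and $n\ge2$ of them are multiple, with multiplicities $m_1,\dots,m_n$. The integers $m,m_1,\dots,m_n$ are pairwise coprime.

**(H3)** ([MT], [I]) If $\bar\kappa(S)=2$, then $S$ contains no curve isomorphic to $\mathbb C$, and $\operatorname{Aut}S$ is finite.

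**(H4)** (Palka–Koras [PK]) If a singular normal $\mathbb Q$-acyclic surface has a resolution with $\bar\kappa=-\infty$, then its smooth locus has $\bar\kappa<2$.

**(H5)** ([L], Theorem 0.1) If $(X,E)$ is a projective log canonical surface pair, with $E$ reduced and $K_X+E$ semiample, then $3\chi(X\setminus E)\ge(K_X+E)^2$.

We start with two topological lemmas. Let $T_b$ be the preimage under $f$ of a small disc about $b$, with $F\subset T_b$, and put $V_b=H_{*+1}(T_b,F)$. For any coefficients, the boundary maps give a decomposition [B]
$$\tilde H_*(F)=\bigoplus_b V_b. \tag{1}$$

**Lemma 1.** Assume that $F$ is connected.

(i) If $V_b=0$, then $F_b$ is reduced and irreducible, and $H_c^{4-j}(F_b)\cong H_j(F)$ for all $j$.

(ii) If $F_0$ is smooth and acyclic, then $V_b=0$ for all $b\ne0$.

*Proof of Lemma 1.* Put $T_b^*=T_b\setminus F_b$. By duality, $H_q(T_b,T_b^*)\cong H_c^{6-q}(F_b)$.

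If $V_b=0$, then $F\to T_b$ is a homology isomorphism, so the monodromy about $b$ acts trivially. The Wang sequence gives $H_q(T_b,T_b^*)\cong H_{q-2}(F)$. In particular $F_b$ is irreducible. It is reduced because $F$ is connected.

For (ii), take coefficients in any field, and let $h$ be the monodromy about $0$. By duality, $H_q(T_0^*)\to H_q(T_0)$ is injective for $q\geq2$. By (1), $H_q(F)\to H_q(T_0)$ is onto. Hence $H_q(F)\to H_q(T_0^*)$ is onto for $q\ge2$.

The Wang sequence now shows that $h-1$ is injective, hence bijective, on $\tilde H_*(F)$. So $\tilde H_*(F)$ maps to zero in $T_0^*$, and therefore equals $V_0$. We conclude by (1). ∎

**Lemma 2.** Let $S$ be a homology plane and $g:S\to\mathbb C^N$ a holomorphic immersion. Suppose that the preimage $M$ of a closed ball is compact with smooth boundary. Then $H_2(M)=0$ with any coefficients.

*Proof of Lemma 2.* Center the ball at $0$. Add to $|g|^2$ a nonnegative plurisubharmonic exhaustion of $S$ which vanishes near $M$. The sum is a strictly plurisubharmonic exhaustion having $M$ as a sublevel set. By Morse theory, $S$ is obtained from $M$ by attaching cells of dimension at most 2. So $H_2(M)$ injects into $H_2(S)=0$. ∎

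From now on $F$ is acyclic and $f$ is not a coordinate. By (1) and Lemma 1, every tube $T_b$ is acyclic, every fiber is reduced and irreducible, and every smooth fiber is a homology plane. Lemma 2, applied to Milnor fibers, shows that $f$ has no isolated critical point. By (H1) and Kaliman's theorem, $\bar\kappa(F)$ is 1 or 2.

We write $t$ for $f$, viewed as a coordinate on the target, and put $K=\mathbb C(t)$.

*The case $\bar\kappa(F)=2$*

**Lemma 3.** Let $(X,D)$ be the log canonical model of a homology plane $S$ with $\bar\kappa(S)=2$.

(i) $X\setminus D=S$, and $D$ is a tree of smooth rational curves $D_i$.

(ii) Write $(K_X+D)|_{D_i}=K_{D_i}+\Delta_i$. The different $\Delta_i$ has coefficient 1 exactly at the nodes of $D$. Its other nonzero coefficients have the form $1-1/r$ with $r\geq2$, and at most one of them is $1/2$.

(iii) $K_X+D\sim\sum a_iD_i$, where some $a_i$ is positive and some $a_i$ is negative.

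*Proof of Lemma 3.* Let $\rho:(\tilde X,\tilde D)\to(X,D)$ be the morphism from a simple normal crossing completion. Suppose that a curve $\Gamma\not\subset\tilde D$ is contracted to a point $p$. Since $S$ is affine, $\Gamma$ meets the connected curve $\tilde D$, and $p\in D$.

So $p$ is a quotient singularity. Hence $\rho^{-1}(p)$ is a tree of smooth rational curves, and each branch of $D$ at $p$ meets it once. These branches are joined to each other by log canonical places, which lie in $\tilde D$. Thus $\tilde D$ is connected near $\rho^{-1}(p)$, and $\Gamma$ meets it only once. Then $\Gamma\cap S\cong\mathbb C$, against (H3). Together with (H1), this gives (i).

For (ii) we use the list of log canonical germs in [KM], Theorem 4.15. A coefficient 1 away from the nodes, or two coefficients $1/2$ on one $D_i$, would give two $(-2)$-curves in the boundary of the minimal log resolution. Both would meet one and the same boundary component, and no other. Their difference would have even intersection with every boundary component. By unimodularity it would be divisible by 2, which is impossible for the difference of two basis vectors.

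In (iii), the relation exists because $S$ is factorial. Some $a_i$ is positive since $K_X+D$ is ample. Some $a_i$ is negative since $S$ has no logarithmic 2-form. ∎

**Lemma 4.** If $\bar\kappa(F)=2$, the general fibers of $f$ are isomorphic to each other.

*Proof of Lemma 4.* After a finite base change, semistable reduction and the log minimal model program for threefolds ([K+], [KM]) give a smooth projective curve $B$ and morphisms
$$(\mathcal X',\mathcal D')\to(\mathcal X,\mathcal D)\to B$$
with the following properties:

- the general fiber of $(\mathcal X,\mathcal D)$ is the pair $(X,D)$ attached to a general fiber of $f$;
- all the fibers $X'_b$ and $X_b$ are reduced, and $\mathcal X'$ is $\mathbb Q$-factorial;
- $(\mathcal X',\mathcal D'+X'_b)$ is dlt and $(\mathcal X,\mathcal D+X_b)$ is log canonical for every $b$;
- $\mathcal L=K_{\mathcal X/B}+\mathcal D$ is ample over $B$ and pulls back to $K_{\mathcal X'/B}+\mathcal D'$.

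We may assume that the monodromy fixes each $D_i$ and each point of $\Delta_i$. Write $\mathcal D=\sum\mathcal D_i$ and $D_b=\mathcal D\cap X_b$.

By adjunction [Ko], the normalization $\mathcal D^\nu\to B$ is a family of nodal curves, whose fiber over $b$ maps birationally onto $D_b$. The points of the $\Delta_i$ define sections, weighted by their coefficients. These sections avoid the nodes of the fibers, and their total weight at any point is at most 1. By Lemma 3(ii), they are therefore disjoint.

Let $q$ be a smooth point of the fiber of $\mathcal D^\nu$ over $b$, with image $p\in D_b$. The corresponding branch of $D_b$ lies on one branch of the normalization of $X_b$. There the boundary, consisting of $D_b$ and the conductor, has at most two branches. We note:

$(*)$ If it has two branches, then $p$ is a limit of nodes of $D$. In particular, two components $\mathcal D_i$ pass through $p$.

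Indeed, the different at $q$ is then 1. Computing it through $\mathcal D^\nu$ instead, we find a section of weight 1 through $q$.

For a point $p$ of $X_b$ or $X'_b$, let $M_p$ be the Milnor fiber at $p$ with the boundary divisor removed. Then
$$1=\chi(F)=\int\chi(M_p)\,d\chi(p), \tag{2}$$
the integral being taken over either special fiber. If $p$ is a normal point of the special fiber outside the boundary, then $b_1(M_p)=0$ by [GS], so $\chi(M_p)\ge1$.

*Step 1: $X_b$ is irreducible.* Let $X_j$ be a component of $X'_b$, and let $E_j$ be its intersection with the other components of $\mathcal D'+X'_b$. Since $X'_b$ is reduced and Cartier, the different on $X_j$ is the reduced curve $E_j$. So $(X_j,E_j)$ is dlt and $K_{X_j}+E_j$ is semiample.

At a point $p\in E_j$, the divisor $\mathcal D'+X'_b$ either has simple normal crossings, or is a diagonal finite quotient of $\{xy=0\}\subset\mathbb C^3$ ([K+], 16.15). In both cases a circle acts on $M_p$ without fixed points, so $\chi(M_p)=0$. Thus (2) gives
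$$1\ge\sum_j\chi(X_j\setminus E_j).$$
By (H5), each term is nonnegative, and it is positive when $K_{X_j}+E_j$ is big. The components of $X_b$ are the images of the $X_j$ with $K_{X_j}+E_j$ big. So there is only one.

It follows that
$$\mathcal L\sim\sum a_i\mathcal D_i+(\text{pull-back of a divisor of some degree }c\text{ on }B). \tag{3}$$
Hence, over a small affine neighborhood of $b$, the ample divisor $\mathcal L$ is trivial on $\mathcal X\setminus\mathcal D$. This variety is thus quasi-affine, and Lemma 2 gives
$$H_2(M_p,\mathbb Z/2)=0\quad\text{for all }p\in X_b\setminus D_b. \tag{4}$$

*Step 2: $X_b$ is normal.* Otherwise $X_b$, being demi-normal, has a double curve. Choose a finite set $\Sigma$, containing the points where $D_b$ meets the double curve, outside which $X_b$ is smooth or has two smooth transversal sheets.

Glue two copies of the normalization crosswise along the double curve. This gives an unramified double cover of $X_b\setminus\Sigma$. Its monodromy along a loop is the parity of the number of passages from one sheet to the other. As $X_b$ is irreducible, some loop has exactly one passage.

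Let $p\in\Sigma\cap D_b$. The analytic branches of $X_b$ at $p$ are connected to each other along double curves, and each carries at most two boundary branches. So they form a chain, starting with a branch of $D_b$. The cover is trivial near $p$, unless the chain ends with a branch of the conductor glued to itself. In that case $D_b$ would be unibranch at $p$, contradicting $(*)$. So the cover extends over $p$.

Remove small balls about the points of $\Sigma\setminus D_b$. The cover extends to a neighborhood in $\mathcal X$ of what remains of $X_b$. It therefore induces a cover of a nearby fiber $X$ with the corresponding $M_p$ removed. This cover is nontrivial, because the loop above can be pushed into $X$.

It extends over each $M_p$, since $H^2(M_p,\partial M_p;\mathbb Z/2)=0$ by (4) and duality. We obtain a connected unramified double cover of the normal surface $X$, and hence of $F$. This contradicts $H^1(F,\mathbb Z/2)=0$.

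*Step 3: the fibers of $\mathcal D^\nu$ are smooth.* Let $p\in D_b$, and let $\bar M_p$ be the Milnor fiber with the boundary divisor kept. It is a Stein rational homology manifold, bounded by the link of the quotient singularity $(X_b,p)$. So $b_1(\bar M_p)=0$ and $\chi(\bar M_p)\ge1$.

Since $D_b$ has at most two branches at $p$, the curve $D\cap\bar M_p$ is the image of a disc, of two discs, or of an annulus. Two discs must meet, by $(*)$. The annulus occurs exactly when the fiber of $\mathcal D^\nu$ has a node over $p$. Thus $\chi(M_p)\geq0$, with strict inequality in the case of a node.

If $\delta$ is the number of nodes, (2) gives $1\ge\chi(X_b\setminus D_b)+\delta$. By (H5), $\chi(X_b\setminus D_b)\ge1$. Hence $\delta=0$.

*Step 4: conclusion.* Each $\mathcal D_i^\nu$ is now a $\mathbb P^1$-bundle with disjoint marked sections. There are at least three of them, since $K_{D_i}+\Delta_i$ is ample. So $\mathcal D_i^\nu=\mathbb P^1\times B$, and the marked sections are constant.

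A general constant section $\Gamma_i$ lies in the smooth locus of $\mathcal X$ and misses the other $\mathcal D_j$. By adjunction, $\mathcal L\cdot\Gamma_i=0$. Putting $\lambda_i=\mathcal D_i\cdot\Gamma_i$, we get from (3)
$$a_i\lambda_i+c=0\quad\text{for all }i. \tag{5}$$

Suppose the family is not isotrivial. A stable family of maximal variation with log canonical general fiber has big relative log canonical divisor ([PX], last proposition of §2). So $\mathcal L\sim_{\mathbb Q}H+E$, with $H$ ample and $E$ effective.

Then $E\cdot\Gamma_i<0$, and the only component of $E$ that can contain a general $\Gamma_i$ is $\mathcal D_i$. Hence $\lambda_i<0$ for every $i$. By (5), the $a_i$ all have the same sign or all vanish. This contradicts Lemma 3(iii). ∎

Let $S$ be the common general fiber. Since $\operatorname{Aut}S$ is finite, there are a subgroup $G\subset\operatorname{Aut}S$ and a Galois extension $K'/K$ with group $G$ such that the generic fiber of $f$ is $(S\times\operatorname{Spec}K')/G$. In particular, the elements of $\mathcal O(S)^G$ are regular functions on the generic fiber.

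By Smith theory [Br], the fixed set in $S$ of an element of prime order $\ell$ is smooth and $\mathbb Z/\ell$-acyclic. By (H3), it is a single point.

**Lemma 5.** The elements of $\mathcal O(S)^G$ are regular on $\mathbb C^3$.

*Proof of Lemma 5.* We must show that they have no pole along any fiber, say $F_0$. Let $v$ be the order of vanishing along $F_0$, and let $\mu_e\subset G$ be an inertia group over $0$. Put $s^e=t$ and $Z^\circ=(S\times\mathbb C_s^*)/\mu_e$.

Over a punctured étale neighborhood of $0$, the families $Z^\circ$ and $\mathbb C^3\setminus F_0$ are isomorphic. Gluing along this isomorphism gives a smooth affine threefold $Z=Z^\circ\cup F_0$, with
$$\mathcal O(Z)=\{\varphi\in\mathcal O(Z^\circ):v(\varphi)\ge0\}.$$
It retracts onto a copy of $T_0$, so it is acyclic.

*Step 1: the action of $\mathbb C^*$ on $Z^\circ$ by scaling $s$ extends to $Z$.* Let $(\tilde X,\tilde D)$ be a simple normal crossing completion of $S$. As $v(t)=1$, the valuation $v$ extends uniquely to $\tilde X\times\mathbb C_s$. The extension is $\frac1e\operatorname{ord}_E$ for a prime divisor $E$ on some smooth model. Let $ea$ be the log discrepancy of $E$ with respect to $\tilde D\times\mathbb C+\tilde X\times0$.

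Take a nonzero $G$-invariant regular logarithmic form $\eta$ of some weight $N$ on $S$. Then $\eta\wedge(dt/t)^N$ is a logarithmic form on $\mathbb C^3$, regular along all horizontal divisors. It is regular along $F_b$ for $b\ne0$, because $\eta\wedge(dt/(t-b))^N$ is logarithmic too. Its order along $F_0$ is at least $N(a-1)$. As $\bar\kappa(\mathbb C^3)=-\infty$, we must have $a<1$.

The vector field $\xi=t\partial_t=\frac1e s\partial_s$ is logarithmic for the pair above. At the generic point of $E$, the logarithmic Jacobian matrix is regular and its determinant has order $ea$. So its inverse has a pole of order at most $ea$. Therefore
$$v(\xi\varphi)\ge v(\varphi)-a .$$
For $\varphi\in\mathcal O(Z^\circ)$ the values of $v$ are integers, so $v(\xi\varphi)\ge v(\varphi)$. Thus $\xi$ preserves $\mathcal O(Z)$, and the action extends. The function $t$ has weight $e$, and $\{t=1\}=S$.

*Step 2: the weights of the action.* By Smith theory, the fixed set $Z^0$ is nonempty and connected. Let $Z^+$ and $Z^-$ be the sets of points whose orbit has a limit as the parameter tends to $0$ and to $\infty$ respectively. Let $d$ be the number of positive weights at a fixed point.

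By [BB], $Z^+$ is locally over $Z^0$ an equivariant product with a representation $\mathbb C^d$, and $\dim Z^-=3-d$. Since $t$ vanishes on $Z^-$, we have $d\geq1$. We claim that $d=1$. Suppose that $d\ge2$.

Assume first that $e=1$. If $t$ vanished on $Z^+$, we would have $Z^+=F_0$ and tangent weights $(+,+,-)$. Then $t$, which generates the ideal of $F_0$, would have negative weight. So $t$ is nonzero on some fiber $\mathbb C^d$ of $Z^+$. Having weight 1, it is linear there. Thus $S$ contains $\mathbb C^{d-1}$, against (H3).

Assume now that $e>1$, and let $\ell$ be a prime dividing $e$. The unique point $z_0\in S$ fixed by $\mu_\ell$ is fixed by $\mu_e$. The set $Z^{\mu_\ell}$ is smooth and connected, and it meets $Z^\circ$ in the orbit of $z_0$. So it is the closure of this orbit. As it contains $Z^0$, the set $Z^0$ is a point and $z_0\in Z^+=\mathbb C^d$.

The nonzero coordinates of $z_0$ have weights divisible by $e$, and $t(z_0)=1$. Hence the polynomial $t|_{Z^+}$, of weight $e$, contains a linear monomial, and the variable in it occurs in no other monomial. Again $S$ contains $\mathbb C^{d-1}$, a contradiction.

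So $d=1$ and $F_0=Z^-$. In particular, $F_0$ carries no nonzero function of positive weight. An element $\varphi\in\mathcal O(S)^G$ has weight 0. If $v(\varphi)=-k<0$, then $t^k\varphi$ would restrict to such a function. Hence $v(\varphi)\geq 0$. ∎

Lemma 5 gives a dominant morphism $\mathbb C^3\to S/G$. So a resolution of $S/G$ has $\bar\kappa=-\infty$, and $G\ne1$. Since $G$ acts freely outside a nonempty finite set, $S/G$ is a singular normal $\mathbb Q$-acyclic surface whose smooth locus has $\bar\kappa=2$. This contradicts (H4), and part (i) of the Theorem is proved.

*The case $\bar\kappa(F)=1$*

Apply (H2) to the geometric generic fiber. The fibration is canonical, $L$ is its only fiber of type $\mathbb C$, and the $m_i$ are distinct. So the fibration, $L$ and the multiple fibers are all defined over $K$.

Let $u,g_1,\dots,g_n\in\mathbb C[x,y,z]$ be irreducible equations for the closures of $L$ and of the multiple $\mathbb C^*$-fibers. Their zero sets are pairwise disjoint in the generic fiber. Each $g_i$ is a unit on $L$, and hence restricts there to a constant $\gamma_i\in K^*$.

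Choose any two of the multiple $\mathbb C^*$-fibers, number them 1 and 2, and put $p=m_1$, $q=m_2$. Take the coordinate $w$ on the base which has the values $0,1,\infty$ on these two fibers and on $L$. Comparing divisors, we find
$$w=\frac{A_1g_1^p}{A_0u^m},\qquad 1-w=\frac{A_2g_2^q}{A_0u^m},\qquad A_1g_1^p+A_2g_2^q=A_0u^m, \tag{6}$$
with $A_0,A_1,A_2\in\mathbb C[t]$ having no common root. No fiber of $f$ is contained in the zero set of $g_1$, $g_2$ or $u$, so the $A_i$ are pairwise coprime.

Consider the following forms, which are defined up to sign, so that their squares are well defined:
$$\theta=\frac{dw}{\sqrt{w(1-w)}}\wedge\frac{du}{u},\qquad 
\Theta=\theta\wedge dt=p\sqrt{\frac{w}{1-w}}\;\frac{dg_1}{g_1}\wedge\frac{du}{u}\wedge dt .$$
Here $\Theta\neq0$. Indeed, $u$ is not constant on the fibers of $w$, since its divisor on the generic fiber is $L$.

The first factor of $\theta$ equals both $\sqrt{w/(1-w)}\;d\log w$ and $-\sqrt{(1-w)/w}\;d\log(1-w)$. Along any divisor, one of these two coefficients has no pole. Hence $\Theta^2/(t-b)^2$ is logarithmic for every $b$. In particular, $\Theta^2$ is regular along every fiber of $f$.

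It is regular along $g_1=0$ and $g_2=0$ because $p,q\ge2$. It is regular along $u=0$ because $g_1$ is constant on $L$. So $\Theta^2$ is regular on $\mathbb C^3$.

Since $\bar\kappa(\mathbb C^3)=-\infty$, the form $\Theta^2/(t-b)^2$ must have a pole along $F_b$. Denote restriction to $F_b$ by a bar. If $A_2(b)\ne0$, the second expression for $\Theta$ shows that
$$\bar g_1\text{ and }\bar u\text{ are algebraically independent.} \tag{7}$$
If $A_2(b)=0$, the same holds with $g_2$ in place of $g_1$.

**Lemma 6.** If $F_b$ is smooth, then $A_0A_1A_2$ does not vanish at $b$, and $\bar\kappa(F_b)\ge0$.

*Proof of Lemma 6.* Since $F_b$ is smooth, $\Theta^2/dt^2$ restricts to a regular form on it. If $A_0A_1A_2(b)\ne0$, this restriction is $\bar\theta^2$. It is logarithmic, and it is nonzero by (7). So $\bar\kappa(F_b)\ge0$.

If $A_0(b)=0$, the restriction is $-p^2(d\log\bar g_1\wedge d\log\bar u)^2$. Then the homology plane $F_b$ carries a nonzero regular logarithmic 2-form, against (H1).

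By symmetry it remains to exclude $A_1(b)=0$. We may take $b=0$. The ring $\mathcal O(F_0)$ is factorial with constant units, and $\gcd(q,m)=1$. So (6) gives, up to constant factors,
$$\bar u=\sigma^q,\qquad \bar g_2=\sigma^m .$$
By (7), $\sigma$ is not constant, and so it has zeros.

Suppose that $m=1$. Write $\gamma_2=\gamma'/\gamma''$ with coprime $\gamma',\gamma''\in\mathbb C[t]$. Then $u$ divides $\gamma''g_2-\gamma'$. Evaluating at a zero of $\sigma$ gives $\gamma'(0)=0$. Hence $\bar u$ divides $\bar g_2$, that is, $\sigma^q$ divides $\sigma$. This is absurd.

Suppose now that $m\geq2$, and let $k$ be the multiplicity of an irreducible factor of $\sigma$. We claim that
$$qmk\Big(\frac1p+\frac1q+\frac1m-1\Big)\ge1. \tag{8}$$

To see this, take a general surface germ, with coordinates $(t,\zeta)$, transversal to the zero curve of this factor. On it, $g_1,g_2,u$ are units times products of factors $\zeta-\zeta_j(t)$, where the $\zeta_j$ are Puiseux series. There are $qk$ factors for $u$ and $mk$ for $g_2$. No two of the three functions have a common root.

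Among the pairs of roots belonging to different functions, choose one, $\zeta_0,\zeta_1$, for which the order $\rho$ of $\zeta_0-\zeta_1$ is largest. Substitute $\zeta=\zeta_0(t)+t^\rho\tau$. Let $G_1,G_2,U\in\mathbb C[\tau]$ be the coefficients of the lowest powers of $t$ in $g_1,g_2,u$.

By the choice of $\rho$, these polynomials are pairwise coprime and at least two of them are nonconstant. The lowest order part of (6) is a linear relation among $G_1^p,G_2^q,U^m$, and it must therefore involve all three. Let $M$ be their largest degree, so that $M\le qmk$. The Mason–Stothers inequality [Ma] gives
$$M\le\deg G_1+\deg G_2+\deg U-1\le M\Big(\frac1p+\frac1q+\frac1m\Big)-1 .$$
This proves (8).

As $p,q,m\geq2$ are pairwise coprime, (8) forces $\{p,q,m\}=\{2,3,5\}$. Then $qm\le15$, and (8) gives $k\ge2$. We finish by showing that $\sigma$ is in fact irreducible.

First, $n=2$. Let $c_i$ be the value of $w$ on the $i$-th multiple fiber, and let $v$ be the order along $F_0$. For an ordered pair $(i,j)$ in place of $(1,2)$, the condition $A_1(0)=0$ reads $v(w-c_i)>v(c_i-c_j)$. Suppose that $n\geq3$ and that this condition fails for $(1,3)$. Then $v(c_1-c_3)\ge v(w-c_1)$, so
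$$v(w-c_3)\ge v(w-c_1)>v(c_1-c_2)=v(c_3-c_2),$$
and the condition holds for $(3,2)$. In either case the argument above gives $m_3\in\{2,3,5\}$. This is impossible, as $m_3$ is prime to $pqm=30$.

Next, on the generic fiber with $L$ removed, $(g_1,g_2,u)$ is an isomorphism onto the surface defined by (6) and $u\neq0$. Indeed, $u$ induces an isomorphism $H_1(F\setminus L)\cong\mathbb Z$. The quotient of this group by the class of a general fiber of $w$ is $\mathbb Z/p\oplus\mathbb Z/q$. So $u$ has degree $pq$ on that fiber, as it has on the target surface, and $u$ is nonconstant on every fiber. The map is thus birational, quasi-finite and onto a smooth surface, so it is an isomorphism.

Let $R=\mathbb C[t]_{(t)}[g_1,g_2,u^{\pm1}]$. By (6), $R/tR=\mathbb C[\bar g_1,\sigma^{\pm1}]$, and by (7) this ring injects into $\mathcal O(F_0)[1/\sigma]$. Every polynomial on $\mathbb C^3$ lies in $R[1/t]$, by the previous paragraph. By this injectivity it lies in $R$. Hence
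$$\mathcal O(F_0)[1/\sigma]=\mathbb C[\bar g_1,\sigma^{\pm1}].$$
The units of this ring are the constant multiples of powers of $\sigma$. Every irreducible factor of $\sigma$ is such a unit, so $\sigma$ is irreducible and $k=1$. This is the desired contradiction. ∎

Lemma 6 proves part (ii) of the Theorem. For part (iii), suppose that all the fibers are smooth. By Lemma 6 the $A_i$ are constants, and we may assume that
$$g_1^p+g_2^q=u^m .$$

If $m\ge2$, the Mason–Stothers inequality on a general line gives $\{p,q,m\}=\{2,3,5\}$. So $(g_1,g_2,u)$ maps $\mathbb C^3$ to Klein's surface, the quotient of $\mathbb C^2$ by the binary icosahedral group. The preimage of the vertex has codimension 2, so its complement is simply connected, and the map lifts to $\mathbb C^2$. Then $u$ is the pull-back of a binary form with at least 12 distinct linear factors. This contradicts the irreducibility of $u$.

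Let $m=1$. By (7), $\bar u$ is nonconstant on every $F_b$, so $\{u=0\}$ meets every fiber. Hence $\gamma_1$ and $\gamma_2$ have no poles in $\mathbb C$. They satisfy $\gamma_1^p+\gamma_2^q=0$. At a zero $b$ of $\gamma_1$, the function $\bar u$ would divide both $\bar g_1$ and $\bar g_2$, and so $\bar u^2$ would divide $\bar u$. Therefore $\gamma_1\in\mathbb C^*$.

Now $u$ divides $g_1-\gamma_1$, and hence it divides $dg_1\wedge du$. It follows that $\theta^2$ itself is regular on $\mathbb C^3$. Its restriction to a general affine plane is a nonzero regular logarithmic bicanonical form on $\mathbb C^2$, which is impossible.

So $f$ has a critical point, and we saw after Lemma 2 that none is isolated. The Theorem is proved. ∎

*Proof of the Corollaries*

In Corollary 1, condition (i) implies all the others. Under (ii), the fibers have the homotopy type of $\mathbb C^3$. Moreover there are no critical points, since the Milnor fiber at a critical point is never acyclic [A]. So (ii) implies (iii), and (iii) implies (i) by part (iii) of the Theorem.

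Under (iv), we may assume that $F_0$ is a plane. Then $f$ is a power of an irreducible polynomial, and the exponent is 1 because a second fiber is irreducible. So (iv) implies (i) by Corollary 2(i), which we prove next.

Let $f$ be an irreducible equation of the plane $P$. Then $F$ is connected, and $V_b=0$ for all $b\ne0$ by Lemma 1(ii). By part (ii) of the Theorem, it suffices to show that $F$ is acyclic.

In case (i) of Corollary 2, $f$ is a unit on the second surface, and so equals a constant $b\ne0$ there. By Lemma 1(i), this surface is the whole fiber $F_b$, and it has the homology of $F$.

In case (ii), the infinite cyclic cover maps to $\mathbb C$ by $\log f$. The homology of the pair formed by this cover and $F$ is a direct sum of copies of the groups $V_b$ with $b\ne0$, so it vanishes. Hence $F$ is acyclic. Finally, (iii) implies (ii). ∎

**Remarks.**

(I) Suppose that $P=\{f=0\}$ is a non-rectifiable plane, with $f$ irreducible. Our results show that $\tilde H_*(F)\neq0$, and that $h-1$ is invertible on this group, where $h$ is the monodromy about $P$. All the other fibers have the compactly supported cohomology of $F$. So the Abhyankar–Sathaye conjecture in three variables is equivalent to the vanishing of the Alexander modules of $P$.

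This vanishing cannot follow from contractibility and $\bar\kappa=-\infty$ alone. The Russell threefold $x+x^2y+z^2+v^3=0$ has both properties. On it, the function $y$ has zero fiber $\mathbb C^2$, while its other fibers have $b_2=2$.

(II) The number of variables cannot be increased. The polynomial in four variables constructed in [O2] has all its fibers isomorphic to $\mathbb C^3$ and becomes a coordinate after adjoining one variable, but it is not a coordinate. So the analogues of Corollary 1(iii), (iv) and of Corollary 2(i), (ii) fail in $\mathbb C^4$.
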